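\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\nn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Hydrodynamic limit of non-gradient energy exchange processes
with unbounded and degenerate rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an energy exchange process, neighbouring sites of a lattice redistribute their
total energy $s$ at random times. We consider reversible processes in which this
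happens at a rate of order $s^m$, $0<m<1$, and assume no gradient condition. We
prove in every dimension, and for all times, that local equilibria with smooth
positive temperature profile are conserved along the nonlinear heat equation with
conductivity $\kappa T^m$, where $\kappa>0$ is given by the Green--Kubo variational
formula. The result covers the processes obtained by Gaspard and Gilbert from
lattices of confined hard discs and spheres. The proof uses a relative entropy
weighted by the temperature, in which the energy current is replaced by the
entropy current.
\end{abstract}

\section{Introduction}

This article derives the heat equation from a class of stochastic energy exchange
processes. The motivation is the programme of Gaspard and
Gilbert~\cite{GG08,GG09} for obtaining Fourier's law from mechanics. They consider
billiard particles confined to the cells of a lattice, as in~\cite{BLPS}, which
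collide with their neighbours only rarely. The first step of the programme
replaces this system by a Markov jump process for the kinetic energies. The second
step is the hydrodynamic limit of that process. We carry out the second step.

The hydrodynamic behaviour of energy exchange processes is understood when the
current is a discrete gradient. Examples are the model of Kipnis, Marchioro and
Presutti~\cite{KMP} and the attractive stick process of Feng, Iscoe and
Sepp\"al\"ainen~\cite{FIS}. The Gaspard--Gilbert processes are not of gradient
type. With their hydrodynamic limit in view, Grigo, Khanin and Sz\'asz~\cite{GKS}
estimated the spectral gap for rates that are bounded below, and
Sasada~\cite{Sas15} did so for the actual rates, which vanish at low energy. The
variational formula for the expected conductivity is studied
in~\cite{Sas16,GG17}. To our knowledge the limit itself has remained open, even in
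one dimension.

The non-gradient method goes back to Varadhan~\cite{Var} and Quastel~\cite{Qua}.
It has been developed for lattice gases in~\cite{FUY,VY}, made quantitative
in~\cite{FGW}, and given a general form for finitely many states per site
in~\cite{BS}. In these works the mobility is bounded. For a non-gradient chain of
oscillators, in which the conserved quantity is the energy, Olla and
Sasada~\cite{OS} obtained the equilibrium fluctuations.

We show that the temperature $\theta$ evolves according to
\begin{equation}\label{heat}
  \gamma\,\partial_t\theta=\kappa\,\dv\big(\theta^m\nabla\theta\big),
  \qquad \theta\colon\R_+\times\T^d\to(0,\infty).
\end{equation}
Here $\gamma$ is the heat capacity of a site, and $m=1/2$ for billiards.

The equilibrium states are products of Gamma distributions, so they have only some
exponential moments. Dirr, Stamatakis and Zimmer~\cite{DSZ},
following~\cite{Sta}, met the same feature in condensing zero range processes.
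They showed that Yau's relative entropy method~\cite{Yau} still applies. It needs
only a one-block estimate and a bound of the Taylor remainder of the flux by the
large deviation rate function. That function grows linearly, and a flux of linear
growth can be bounded by it. This is our starting point, and two difficulties have
to be overcome.

The first is that the flux potential in~\eqref{heat} is $T^{m+1}$ and the mobility
is $T^{m+2}$. Neither is controlled by the entropy, and we have no bound on any
moment of the energies beyond the first. We therefore weight the relative entropy
with the local temperature. The energy then enters only through its conserved
total, and the energy current disappears. Its place is taken by the entropy
current, whose potential $T^m$ is sublinear, so that the argument of~\cite{DSZ}
closes. For partial differential equations this weighting is the relative energy
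method of Dafermos~\cite{Daf} and Feireisl and Novotn\'y~\cite{FN}; see~\cite{BF}
for measure-valued solutions. There a local entropy inequality is part of the
notion of solution. Here it has to be proved for the particle system, which is
done in Theorem~\ref{LEI}. Entropies of marginals and their boundary terms were
used by Holley and Stroock~\cite{HS} and by Fritz~\cite{Fri}. We need the exact
limit of the boundary term, and not only a bound on it.

The second difficulty is Varadhan's decomposition of closed forms, for rates that
degenerate at zero and are unbounded at infinity. We prove it in
Theorem~\ref{CF}. The proof combines the sublinear growth of stationary cocycles,
familiar from stochastic homogenisation~\cite{Koz}, with a coupling to a reservoir
that removes the conservation law. The decomposition is applied to a two-scale
limit, in the spirit of~\cite{Ngu}, of the gradient of the density of the process.

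As in~\cite{DSZ}, the initial state is a local equilibrium in the sense of
relative entropy. The first step of the programme, from the billiard to the Markov
process, is not addressed here.

\paragraph{Plan of the paper} Section~\ref{Model} introduces the processes and the
conductivity, and describes the billiard examples. The results are stated in
Section~\ref{Results} and proved in Section~\ref{Proofs}.

\section{The particle model}\label{Model}

Fix $d\geq1$, $\gamma\geq1$ and $0<m<1$. A configuration $\eta$ assigns an energy
$\eta_x>0$ to each site of the discrete torus $\T_N^d$, or of $\Z^d$. We write
$\tau_x$ for the translations, $|x|$ for the maximum norm of a site, and
$\La_\ell=\{|x|\leq\ell\}$. For a bond $b=(x,y)$, $y=x+e_i$, put
$s_b=\eta_x+\eta_y$ and $r_b=\eta_x/s_b$. For $\alpha\in(0,1)$ the configuration
$\eta^{b,\alpha}$ is obtained by replacing $(\eta_x,\eta_y)$ with
$(\alpha s_b,(1-\alpha)s_b)$, and
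$\nabla_bg(\eta,\alpha)=g(\eta^{b,\alpha})-g(\eta)$. Let $B$ be the
Beta$(\gamma,\gamma)$ distribution. The diffusively rescaled \emph{energy exchange
process} has the generator
\[
  L_Ng=N^2\sum_b s_b^m\int_0^1k(r_b,\alpha)\,\nabla_bg\,B(d\alpha).
\]
We assume that the kernel $k$ is measurable and that, for some $k_0,\ee_0>0$,
\begin{equation}\label{K}
  k(r,\alpha)=k(\alpha,r)=k(1-r,1-\alpha)\geq k_0,\qquad
  \sup_r\int k(r,\alpha)^{1+\ee_0}B(d\alpha)<\infty .
\end{equation}
The total energy is conserved and the rates are bounded on each energy shell, so
the process is well defined. Its law at time $t$ is denoted by $\mu_t^N$.

Let $\lambda$ be the product of the measures $z^{\gamma-1}dz/\Gamma(\gamma)$. The
equilibrium state $\nu_T$ of temperature $T>0$ is the product measure with
marginal $\nu_T^1(dz)=T^{-\gamma}e^{-z/T}\lambda(dz)$, and $\nu:=\nu_1$. For a
positive function $\theta$ on $\T^d$, the product measure with temperature
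$\theta(x/N)$ at $x$ is $\nu_\theta^N$. For a measure $\pi$ on configurations set
\[
  \nn_b^\pi(d\eta,d\alpha)=\tfrac12s_b^m\,k(r_b,\alpha)\,\pi(d\eta)B(d\alpha),
  \qquad \nn_b:=\nn_b^\lambda,\quad \nn_b^T:=\nn_b^{\nu_T}.
\]
The measures $\nn_b$ and $\nn_b^T$ are invariant under the involution
$\iota_b(\eta,\alpha)=(\eta^{b,\alpha},r_b)$. Hence $\lambda$ and $\nu_T$ are
reversible, and the Dirichlet form of the bond $b$ is
$\E_b(f,g)=\int\nabla_bf\,\nabla_bg\,d\nn_b$. We put $\E_b(f)=\E_b(f,f)$.

For a finite set $\La$ let $\bar\eta_\La$ be the mean energy in $\La$. Let
$\Pi_\La$ be the conditional expectation, under $\lambda$ or any $\nu_T$, given
$\bar\eta_\La$ and the energies outside $\La$. Sasada~\cite{Sas15} proved that for
a chain of $n$ sites with $k\equiv1$, the unscaled dynamics on the shell of mean
energy $e$ has spectral gap at least $ce^mn^{-2}$. We use this only for fixed $n$.
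Since a box has a Hamiltonian path and $k\geq k_0$, it gives
\begin{equation}\label{gap}
  \int\bar\eta_\La^m\,(g-\Pi_\La g)^2\,d\pi
  \leq C_\La\sum_{b\subset\La}\int(\nabla_bg)^2\,d\nn_b^\pi,
  \qquad\pi=\lambda\text{ or }\nu_T,
\end{equation}
for every box or segment $\La$.

We denote relative entropy by $\mathcal H$. For a product measure $\pi$, and sets
$A$ that cover each site at most $n$ times, the marginals satisfy Shearer's
inequality
\begin{equation}\label{Shearer}
  \textstyle\sum_A\mathcal H(\mu_A|\pi_A)\leq n\,\mathcal H(\mu|\pi).
\end{equation}
We also use the entropy inequality
$\int g\,d\mu\leq\mathcal H(\mu|\pi)+\log\int e^gd\pi$. If $f=f_t^N$ is the density
of $\mu_t^N$ with respect to $\lambda$, then $f_A$ is the density of its marginal
on $A$, and
\[
  S_A(t)=-\int f_A\log f_A\,d\lambda
\]
is the entropy in $A$.

Next we define the conductivity, working on $\Z^d$. Put $b_i=(0,e_i)$. A
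\emph{form} at temperature $T$ is an element $\omega=(\omega_i)$ of
$\bigoplus_{i\leq d}L^2(\nn_{b_i}^T)$, with inner product $(\cdot,\cdot)_T$ and
norm $\|\cdot\|_T$. It is extended to all bonds by
$\omega_{(x,x+e_i)}=\tau_x\omega_i$. It is \emph{closed} if for each box $\La$
there is a measurable \emph{potential} $F$ with $\nabla_bF=\omega_b$ almost
everywhere for all $b\subset\La$. Applying~\eqref{gap} to the arctangent of the
difference shows that two potentials differ by a function of $\bar\eta_\La$ and
the energies outside $\La$. The \emph{exact} forms and the \emph{linear} forms are
\[
  (\nabla\Gamma_g)_i=\sum_y\nabla_{b_i}\tau_yg,\qquad
  \omega^p_i=p_i\big(\eta_0-\eta_0^{b_i,\alpha}\big),
\]
where $g$ is a bounded measurable local function and $p\in\R^d$. The form
$\omega^p$ is closed, with potential $\sum_{x\in\La}(p\cdot x)\eta_x$. By scaling
and lattice symmetry there is a number $\kappa\geq0$ such that
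\begin{equation}\label{GK}
  \inf_g\|\omega^p+\nabla\Gamma_g\|_T^2=\kappa\,T^{m+2}|p|^2 .
\end{equation}
This is the Green--Kubo variational formula. We show below that $\kappa>0$. For
smooth positive initial data, equation~\eqref{heat} then has a unique smooth
positive solution for all times, by the maximum principle and standard
quasilinear theory~\cite{LSU}.

\subsection{The Gaspard--Gilbert processes}

Two neighbouring particles with isotropically distributed velocities collide at a
rate proportional to their normal relative velocity, and exchange their normal
velocities. This gives $m=1/2$ and the following kernels, up to a constant
factor~\cite{GG08,GG09,Sas15}. For spheres, $\gamma=3/2$ and
\begin{equation}\label{GG3}
  k(r,\alpha)=\Big(\frac{\min\{r,1-r,\alpha,1-\alpha\}}
  {r(1-r)\alpha(1-\alpha)}\Big)^{1/2}.
\end{equation}
For discs, $\gamma=1$ and
\begin{equation}\label{GG2}
  k(r,\alpha)=u_+^{-1/2}\,\mathsf K\big(\sqrt{u_-/u_+}\,\big),
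\end{equation}
where $u_-\leq u_+$ are the numbers $\min\{r,\alpha\}$ and $1-\max\{r,\alpha\}$ in
increasing order, and $\mathsf K$ is the complete elliptic integral of the first
kind.

\section{Main Results}\label{Results}

The first result concerns equilibrium only. It is what identifies the transport
coefficient.

\begin{theorem}[Closed forms]\label{CF}
Every closed form at temperature $T$ can be written uniquely as
$\omega^p+\omega'$, with $p\in\R^d$ and $\omega'$ in the closure of the exact
forms. Moreover $\kappa>0$.
\end{theorem}

The second result is a local form of the second law of thermodynamics. We call
$\mu_0^N$ \emph{regular} if its density with respect to $\nu$ is bounded above and
below by positive constants, which may depend on $N$. For $0<\delta<1/4$ put
$R=\lfloor\delta N\rfloor$ and $A_a=a+\La_R$. Given a constant $w_0>0$ and a smooth
function $w\geq0$ on $[0,t_*]\times\T^d$, define
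\[
  P_N(t_1)=N^{-d}\int_0^{t_1}\Big\{w_0\,\dot S_{\T_N^d}(t)
  +\frac1{|\La_R|}\sum_{a\in\T_N^d}w(t,a/N)\,\dot S_{A_a}(t)\Big\}dt .
\]
The corresponding macroscopic weight is $\Theta=w_0+w^\delta$, where
$w^\delta(t,u)$ is the mean of $w(t,\cdot)$ over $u+[-\delta,\delta]^d$.

\begin{theorem}[Local entropy inequality]\label{LEI}
Let $t_*>0$, and let $\mu_0^N$ be regular with $\mathcal H(\mu_0^N|\nu)\leq CN^d$.
Every subsequence has a further subsequence for which there are probability
measures $Y_{t,u}(dT)$ on $(0,\infty)$, with expectations written $\av{\cdot}$,
such that $\iint\av T\,du\,dt<\infty$ and the following hold.

\emph{(i)} If $G$ is continuous and $v$ is local and measurable, with
$|v|\leq C(1+\bar\eta_\La^m)$ for some box $\La$, then for $t_1\leq t_*$
\[
  \int_0^{t_1}N^{-d}\sum_xG(t,x/N)\,\mu_t^N(\tau_xv)\,dt
  \longrightarrow\int_0^{t_1}\!\!\int_{\T^d}G\,\av{\nu_T(v)}\,du\,dt .
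\]

\emph{(ii)} For all $w_0,w,\delta$ as above and $t_1\leq t_*$,
\begin{equation}\label{eqLEI}
  \liminf_NP_N(t_1)\geq-\frac\kappa m\int_0^{t_1}\!\!\int_{\T^d}
  \av{T^m}\Big(\Delta\Theta+m\frac{|\nabla\Theta|^2}{\Theta}\Big)du\,dt .
\end{equation}
\end{theorem}

Part (i) plays the role of the one-block estimate. Part (ii) involves only the
sublinear function $T^m$. It is enough to give the main result.

\begin{theorem}[Hydrodynamic limit]\label{HL}
Assume~\eqref{K}. Let $\theta$ be the solution of~\eqref{heat} with smooth
positive initial profile $\theta_0$. For each $t_*>0$ there is a constant $C$ such
that, for all initial laws $\mu_0^N$ and all $t\leq t_*$,
\[
  \limsup_{N\to\infty}N^{-d}\,\mathcal H(\mu_t^N|\nu_{\theta_t}^N)
  \leq C\limsup_{N\to\infty}N^{-d}\,\mathcal H(\mu_0^N|\nu_{\theta_0}^N).
\]
In particular, if $\mathcal H(\mu_0^N|\nu_{\theta_0}^N)=o(N^d)$, then
$\mathcal H(\mu_t^N|\nu_{\theta_t}^N)=o(N^d)$ for every $t\geq0$, and for
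$G\in C(\T^d)$
\begin{equation}\label{LLN}
  \int\Big|N^{-d}\sum_xG(x/N)\eta_x-\gamma\int_{\T^d}G\,\theta_t\,du\Big|
  \,d\mu_t^N\longrightarrow0 .
\end{equation}
\end{theorem}

For the billiard examples we obtain Fourier's law with a conductivity proportional
to the square root of the temperature.

\begin{cor}\label{GGcor}
In every lattice dimension, the conclusions of Theorem~\ref{HL} hold for the
Gaspard--Gilbert processes~\eqref{GG3} and~\eqref{GG2}. The hydrodynamic equation
is $\gamma\,\partial_t\theta=\kappa\dv(\sqrt\theta\,\nabla\theta)$, with $\kappa>0$
given by~\eqref{GK}.
\end{cor}

\section{Proofs}\label{Proofs}

Throughout, $[z]_a$ is the truncation of $z\in\R$ to $[-a,a]$.

\subsection{Proof of Theorem~\ref{CF}}

We begin with a functional that recovers $p$. Let $c_m=\Gamma(\gamma+m)/\Gamma(\gamma)$
and
\[
  h_i=\eta_{e_i}^m-\eta_0^m,\qquad
  \sigma_i=\frac{\nabla_{b_i}h_i}{s_{b_i}^m\,k(r_{b_i},\alpha)} .
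\]
Then $|\sigma_i|\leq2/k_0$. Since $\Pi_{b_i}h_i=0$,
\begin{equation}\label{sigma}
  \int\sigma_i\nabla_{b_i}g\,d\nn_{b_i}^\pi=\int h_i\,g\,d\pi,
  \qquad\pi=\lambda\text{ or }\nu_T .
\end{equation}

\begin{lemma}\label{slope}
If $\omega=\omega^p+\omega'$ with $\omega'$ in the closure of the exact forms, then
$\int\sigma_i\omega_i\,d\nn_{b_i}^T=m\,c_mT^{m+1}p_i$.
\end{lemma}

\begin{proof}
The functional is continuous. By~\eqref{sigma}, its value on $\nabla\Gamma_g$ is
\[
  \textstyle\sum_y\big\{\operatorname{Cov}(\eta_{e_i}^m,\tau_yg)
  -\operatorname{Cov}(\eta_0^m,\tau_yg)\big\}=0 .
\]
Its value on $\omega^p$ is
$p_i\operatorname{Cov}(\eta_0^m,\eta_0)=m\,c_mT^{m+1}p_i$.
\end{proof}

This proves the uniqueness of $p$ and that $\kappa>0$. For the existence of the
decomposition we may take $T=1$ by scaling. Let $\EE$ denote expectation under
$\nu$, and let $\omega$ be closed.

Write $\eta+q\delta_x$ for the configuration with the energy $q$ added at $x$.Because $\gamma\geq1$,
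\begin{equation}\label{shift}
  \text{for $0<q\leq1$ and $\eta\sim\nu$, the law of $\eta+q\delta_x$ is at most
  $e\,\nu$.}
\end{equation}
So we can define, almost surely, the \emph{transfer}
\[
  X_q(x,y)=F(\eta+q\delta_y)-F(\eta+q\delta_x),
\]
where $F$ is a potential in any box containing $x$ and $y$. It does not depend on
the box or on the potential. It is covariant under translations, and
$X_q(x,y)+X_q(y,z)=X_q(x,z)$.

\begin{lemma}\label{sublin}
There is $p\in\R^d$ such that the transfers of $\omega-\omega^p$ satisfy
\[
  \max_{|y|\leq4\ell}\int_0^1\EE\Big[(1+\eta_0^m)
  \min\{X_q(0,y)^2,\ell^{d+2}\}\Big]dq=o(\ell^2).
\]
\end{lemma}

\begin{proof}
Let $b=(x,y)$ be a bond. Since $k\geq k_0$, we have
$\EE[s_b^m(F-\Pi_bF)^2]\leq C\|\omega\|_1^2$. The function $\Pi_bF$ takes the same
value at $\eta+q\delta_x$ and at $\eta+q\delta_y$, and both configurations have
$s_b\geq q$. By~\eqref{shift},
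\begin{equation}\label{nn}
  \EE X_q(x,y)^2\leq Cq^{-m}.
\end{equation}
Put $p_i(q)=\EE X_q(0,e_i)$. Join $0$ to $y$ by $d$ straight legs and apply the mean
ergodic theorem on each of them. This gives
$\|X_q(0,y)-p(q)\cdot y\|_{L^2(\nu)}=o(|y|)$ for each $q$. For $q+q'\leq1$,
\[
  X_{q+q'}(0,y)(\eta)=X_{q'}(0,y)(\eta+q\delta_y)+X_q(0,y)(\eta+q'\delta_0).
\]
Together with~\eqref{shift} this shows that $p(q+q')=p(q)+p(q')$. As $p(\cdot)$ is
measurable, $p(q)=qp$ for some $p$. The transfers of $\omega^p$ are
$q\,p\cdot(y-x)$, so after subtracting $\omega^p$ we may assume $p=0$. The function
$q^{-m}$ is integrable, and dominated convergence yields
\begin{equation}\label{unweighted}
  \max_{|y|\leq4\ell}\int_0^1\EE X_q(0,y)^2dq=o(\ell^2).
\end{equation}

It remains to treat the weight. Let $\phi_K(z)=z^m\one_{z>K}$ and
$\ee_K=\EE\phi_K(\eta_0)$. Let $\mathcal G$ be the event that
$\sum_{|j|\leq4\ell}\phi_K(\eta_{je_i})\leq20\,\ell\ee_K$ for every $i$. Its
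complement has probability exponentially small in $\ell$. Because of the
truncation at $\ell^{d+2}$, it contributes $o(1)$. Consider a leg $z_j=z_0+je$,
$0\leq j\leq n\leq4\ell$, with $e=\pm e_i$. By the Cauchy--Schwarz inequality and
translation invariance,
\[
  \EE\big[\phi_K(\eta_0)\one_{\mathcal G}X_q(z_0,z_n)^2\big]
  \leq n\,\EE\Big[X_q(z_0,z_1)^2
  \sum_{j<n}\phi_K(\eta_{-je})\,\tau_{-je}\one_{\mathcal G}\Big].
\]
If one of the indicators on the right equals one, the whole sum is at most
$20\,\ell\ee_K$. By~\eqref{nn} the right side is at most $C\ee_K\ell^2q^{-m}$. The
quantity in the lemma is therefore at most $(1+K^m)\,o(\ell^2)+C\ee_K\ell^2$. Let
$\ell\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{lemma}\label{onesite}
For bounded measurable $g$ on $(0,\infty)$,
\[
  \int(1+z^m)\big(g-\nu^1_1(g)\big)^2d\nu_1^1
  \leq C\int_0^1\!\!\int(1+z^m)\big(g(z+q)-g(z)\big)^2\,\nu_1^1(dz)\,dq .
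\]
\end{lemma}

\begin{proof}
Let $I_j=[j/2,(j+1)/2)$ for $j\geq0$. Let $g_j$ be the Lebesgue mean of $g$ on $I_j$,
and let $D_j$ be the part of the double integral with $z\in I_j$. Put
\[
  m_j=\int_{I_j}(1+z^m)\,d\nu_1^1\asymp(1+j)^{\gamma-1+m}e^{-j/2}.
\]
For $z\in I_j$ we have $I_{j+1}\subset(z,z+1)$, so
$\int_{I_j}(1+z^m)(g-g_{j+1})^2d\nu_1^1\leq2D_j$. For $j\geq1$ the density of
$(1+z^m)\nu_1^1$ on $I_j$ is comparable to $m_j$. Hence
$m_j(g_{j+1}-g_j)^2\leq CD_j$, and
\[
  \sum_jm_j(g_{j+1}-g_1)^2
  \leq C\sum_jm_j\sum_{1\leq i\leq j}e^{(j-i)/4}(g_{i+1}-g_i)^2\leq C\sum_iD_i .
\]
This proves the inequality with $g_1$ in place of $\nu_1^1(g)$. Finally,
$(\nu_1^1(g)-g_1)^2\leq\int(g-g_1)^2d\nu_1^1$.
\end{proof}

Assume now that $\omega^p$ has been subtracted, so that Lemma~\ref{sublin} applies
to $\omega$. We approximate $\omega$ by exact forms. Fix a large constant $A$. In
what follows $o(\cdot)$ refers to $\ell\to\infty$ with $A$ fixed, and $C$ does not
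depend on $A$. Let $\La=\La_\ell$, and let $F$ be a potential in $\La_{3\ell}$.

\emph{The reservoir.} Put $M=\lceil A\ell^{d/2}\rceil$. Choose disjoint sets
$J_1,\dots,J_M$ in $\La_{3\ell}\setminus\La_{2\ell}$, each with
$\lfloor\ell^d/M\rfloor$ sites. Take the following auxiliary variables, independent
of each other and of $\eta$: a configuration $\xi\sim\nu$ outside $\La$, uniform
sites $j_l\in J_l$, and a number $\rho$ uniform in $[M/3,2M/3]$. From now on $\EE$
includes these variables. For $r\in[0,M]$ set
\[
  \xi(r)=\xi+\sum_{l=1}^M\min\{1,(r-l+1)_+\}\,\delta_{j_l}.
\]
Thus $\xi(r)$ contains the additional energy $r$, which is added to one site at a
time. Let $\varrho\leq e$ be the density of $\xi_j+1$ with respect to $\nu_1^1$. For
integer $l$ the law of $\xi(l)$ has the density
\[
  Z_l(\xi)=\prod_{l'\leq l}\frac1{|J_{l'}|}\sum_{j\in J_{l'}}\varrho(\xi_j).
\]
Under $\nu$ this is a martingale of mean one, and $\nu(Z_M^2)\leq e^{CA^2}$. Let
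$\mathcal K=\{\max_lZ_l(\xi(M))\leq A'\}$. By the Cauchy--Schwarz and maximal
inequalities, the probability of $\mathcal K^c$ is at most $(e^{CA^2}/A')^{1/2}$.
Choose $A'$ so that this is at most $1/A$. Note that $Z_l(\xi(M))=Z_l(\xi(l))$, and
that $\xi(l)$ is independent of $j_{l+1}$. With~\eqref{shift} this gives, for
$l\leq r\leq l+1$:
\begin{equation}\label{res}
  \text{given $j_{l+1}$, the law of $\xi(r)$ restricted to $\mathcal K$ is at most
  $eA'\nu$.}
\end{equation}

\emph{The approximating function.} Let $\Sigma=\sum_{x\in\La}(\eta_x-\gamma)$. When
$|\Sigma|\leq M/3$, let $\hat\eta$ be the configuration equal to $\eta$ in $\La$ and
to $\xi(\rho-\Sigma)$ outside. Let $0\leq\chi\leq1$ be $8/M$-Lipschitz, equal to one
on $[-M/8,M/8]$ and to zero outside $[-M/4,M/4]$. With $a=\ell^{1+d/2}$ define
\[
  \Phi(\eta)=\one_{\mathcal K}\,\chi(\Sigma)\,\big[F(\hat\eta)-c\big]_a .
\]
The constant $c$ depends on the auxiliary variables. It is chosen, by continuity,
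so that $\Phi$ has mean zero in $\eta$. We claim that, uniformly in $x\in\La$,
\begin{equation}\label{step}
  \int_0^1\EE\Big[(1+\eta_x^m)\big(\Phi(\eta+q\delta_x)-\Phi(\eta)\big)^2\Big]dq
  \leq C\ell^2/A^2+o(\ell^2).
\end{equation}

The change in $\chi$ contributes at most $Ca^2/M^2\leq C\ell^2/A^2$. For the other
part we may assume that $\mathcal K$ occurs and $|\Sigma|\leq M/4+1$. Adding $q$ at
$x$ lowers $r=\rho-\Sigma$ by $q$. Split $[r-q,r]$ at the integer it may contain.
The change of $F(\hat\eta)$ is then a sum of at most two transfers
$X_{q'}(j,x)(\zeta)$. Here $q'$ is the length of a piece $[r',r'+q']\subset[l,l+1]$,
the site $j$ is $j_{l+1}$, and $\zeta$ equals $\eta+(r-r'-q')\delta_x$ in $\La$ and
$\xi(r')$ outside.

Given $\eta$, the density of $r$ is at most $3/M$. At the cost of a factor $3$ we
may thus regard $r$ as uniform in $[0,M]$ and independent of everything else. If
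$\varphi$ is its fractional part, then $q'$ is $\min\{q,\varphi\}$ for the first
piece and $q-\varphi$ for the second. In both cases $q'$ has a bounded density.
By~\eqref{shift} and~\eqref{res}, the joint law of $(q',j,\zeta)$ on $\mathcal K$ is
at most $CA'$ times the product of Lebesgue measure, the uniform law on
$\bigcup J_l$, and $\nu$. Also $\eta_x\leq\zeta_x$, $|j-x|\leq4\ell$, and the
truncated difference is at most $2a$. So Lemma~\ref{sublin} bounds this part by
$o(\ell^2)$, and~\eqref{step} follows.

Let $\EE_x$ be the average over $\eta_x$. By Lemma~\ref{onesite},
\begin{equation}\label{Glauber}
  \EE\big[(1+\eta_x^m)(\Phi-\EE_x\Phi)^2\big]\leq C\ell^2/A^2+o(\ell^2).
\end{equation}
The Efron--Stein inequality then gives $\EE\Phi^2\leq a^2(C/A^2+o(1))$. By
Chebyshev's inequality, the event
\[
  \mathcal B=\mathcal K^c\cup\{|\Sigma|>M/8\}\cup\{|F(\hat\eta)-c|\geq a\}
\]
has probability at most $C/A+o(1)$.

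Let $\bar\Phi$ be the average of $\Phi$ over the auxiliary variables. It is a
bounded function of the energies in $\La$. Norms on a bond $b$ are taken in
$L^2(\nn_b^1)$, including the auxiliary variables where they occur.

\emph{Interior bonds.} An exchange on $b\subset\La$ preserves $\Sigma$. Hence
$\nabla_b\Phi=\vartheta\,\omega_b(\hat\eta,\alpha)$ with $0\leq\vartheta\leq1$. The
factor $\vartheta$ vanishes outside $\mathcal K\cap\{|\Sigma|\leq M/4\}$. It equals
one unless $\mathcal B$ occurs at $\eta$ or at $\eta^{b,\alpha}$, and this
exceptional set has measure at most $CA^{-1/2}+o(1)$.

Let $\tilde\eta$ equal $\eta$ in $\La$ and $\xi$ outside. It has law $\nu$ and agrees
with $\hat\eta$ in $\La_{2\ell}$. Approximate $\omega_b$ by a function of $\alpha$ and
the energies within distance $\ell$ of the first site of $b$. By~\eqref{res},
\[
  \|\vartheta\{\omega_b(\hat\eta,\alpha)-\omega_b(\tilde\eta,\alpha)\}\|=o(1).
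\]
By the integrability of $\omega_i^2$, we have
$\|(1-\vartheta)\omega_b(\tilde\eta,\alpha)\|\leq\ee(A)+o(1)$, where $\ee(A)\to0$ as
$A\to\infty$. Both bounds are uniform in $b$. Averaging over the auxiliary
variables, we find that $\nabla_b\bar\Phi$ is within $\ee(A)+o(1)$ of the
conditional expectation of $\omega_b$ given $\alpha$ and the energies in $\La$. By
martingale convergence, the distance of this conditional expectation from
$\omega_b$ tends to zero on average over $b\subset\La$.

\emph{Boundary bonds.} Suppose that $b$ joins $x\in\La$ to a site outside $\La$. The
function $\EE_x\bar\Phi$ is not changed by an exchange on $b$. By the invariance
under $\iota_b$ and~\eqref{Glauber},
\[
  \|\nabla_b\bar\Phi\|^2\leq C\,\EE\big[(1+\eta_x^m)(\bar\Phi-\EE_x\bar\Phi)^2\big]
  \leq C\ell^2/A^2+o(\ell^2).
\]
There are $O(\ell^{d-1})$ such bonds.

Put $g=\bar\Phi/|\La|$. Then
$(\nabla\Gamma_g)_i=|\La|^{-1}\sum_x\tau_{-x}\nabla_{(x,x+e_i)}\bar\Phi$, and the
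triangle inequality gives
$\|\nabla\Gamma_g-\omega\|_1\leq C\ee(A)+C/A+o(1)$. Letting $\ell\to\infty$ and then
$A\to\infty$ proves Theorem~\ref{CF}. \qed

\subsection{Proof of Theorem~\ref{LEI}}

By reversibility, the density of $\mu_t^N$ with respect to $\nu$ stays between the
same two constants as at time zero. For fixed $N$ its time derivative is
$O(1+\sum_x\eta_x)$. We may therefore differentiate under the integral and obtain
\begin{equation}\label{dS}
  \dot S_A=N^2\sum_b\E_b(f,\log f_A).
\end{equation}
Take for $A$ the whole torus and use $\E_b(f,\log f)\geq4\E_b(\sqrt f)$. With the
conservation of energy and the entropy inequality this gives
\begin{equation}\label{apriori}
  \mathcal H(\mu_t^N|\nu)+\sum_x\mu_t^N\big(\eta_x+|\log\eta_x|\big)\leq CN^d,
  \qquad\int_0^{t_*}\sum_b\E_b(\sqrt f)\,dt\leq CN^{d-2}.
\end{equation}
We use repeatedly the identity
\begin{equation}\label{sqrt}
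  \nabla_bf=2\sqrt f\,\nabla_b\sqrt f+(\nabla_b\sqrt f)^2 .
\end{equation}

\emph{Local equilibrium.} Consider the measures
$dt\,du\,\mu_t^N\circ\tau_{\lfloor Nu\rfloor}^{-1}$, restricted to the energies in a
fixed box. By~\eqref{Shearer} and~\eqref{apriori} they have bounded entropy with
respect to $dt\,du\,\nu$, so their densities are weakly compact in $L^1$. Along a
subsequence they converge, for every box, to a limit $dt\,du\,\bar\mu_{t,u}$. The
measures $\bar\mu_{t,u}$ are translation invariant. Since $m<1$ and the mean energy
is bounded, the convergence extends to the functions $v$ in~(i).

A \emph{test function} $V$ is a finite sum of products $G(t,u)v(\eta,\alpha)$. Here
$v$ is bounded, local and measurable, and $G$ is a continuous function times the
indicator of a time interval. Write $V_x=V(t,x/N,\tau_x\eta,\alpha)$ and
\[
  \Xi_i^N(V)=N^{1-d}\int_0^{t_*}\sum_x\int V_x\,\nabla_bf\,d\nn_b\,dt,
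  \qquad b=(x,x+e_i).
\]
Let $\mathfrak N_i=dt\,du\,\nn_{b_i}^{\bar\mu_{t,u}}$. By~\eqref{sqrt},
\eqref{apriori} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Xi}
  \limsup_N|\Xi_i^N(V)|\leq C\|V\|_{L^2(\mathfrak N_i)} .
\end{equation}
The same bound holds with absolute values inside the integrals. So uniformly small
changes of $G$, such as those caused by a fixed lattice shift, do not affect the
limits below.

We have $\int V\nabla_bf\,d\nn_b=\int(V\circ\iota_b-V)f\,d\nn_b$. Dividing~\eqref{Xi}
by $N$ shows that $\nn_b^{\bar\mu_{t,u}}$ is invariant under $\iota_b$ for almost
every $(t,u)$. The factor $s_b^mk$ is positive and invariant, so
$\bar\mu_{t,u}\otimes B$ is invariant as well. By~\eqref{gap}, the density of
$\bar\mu_{t,u}$ in a box is then a function of the total energy in the box. Given
this total, the energies have a rescaled Dirichlet distribution. As the box grows,
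the mean energy converges by the ergodic theorem to a finite limit $\gamma T(\eta)$,
and the marginals of the Dirichlet distribution converge to those of
$\nu_{T(\eta)}$. We have $T>0$ because $\eta_0>0$ almost surely. Thus
$\bar\mu_{t,u}=\int\nu_T\,Y_{t,u}(dT)$, and $\av T$ is integrable by Fatou's lemma.
This proves~(i).

\emph{The limiting form.} Choose a further subsequence along which $\Xi_i^N$
converges on a countable set of test functions dense in $L^2(\mathfrak N_i)$.
By~\eqref{Xi} there is $\omega_i\in L^2(\mathfrak N_i)$ such that
\begin{equation}\label{omega}
  \Xi_i^N(V)\longrightarrow\int V\omega_i\,d\mathfrak N_i
  \quad\text{for all test functions }V.
\end{equation}
Since $T$ is a function of $\eta$, we can view $\omega$ as a form at temperature $T$
for almost every $(t,u,T)$ with respect to $dt\,du\,Y_{t,u}(dT)$.

\begin{lemma}\label{ident}
There is a measurable function $p=p(t,u,T)\in\R^d$ such that, almost everywhere,
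\begin{equation}\label{fourier}
  \|\omega\|_T^2=\kappa T^{m+2}|p|^2,\qquad
  (\omega,\omega^{p'})_T=\kappa T^{m+2}\,p\cdot p'\quad(p'\in\R^d).
\end{equation}
In the sense of distributions in $u$,
\begin{equation}\label{grad}
  \nabla\av{T^m}=m\av{T^{m+1}p}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\omega$ is closed. Fix a box $\La$. For a bounded local $v(\eta)$
put $\tilde v=\bar\eta_\La^m(v-\Pi_\La v)$, and let $h=\sqrt f-\Pi_\La\sqrt f$. Since
$\Pi_\La\tilde v=0$,
\[
  \int\tilde vf\,d\lambda=\int\tilde v\,(2h\sqrt f-h^2)\,d\lambda .
\]
By~\eqref{gap} and~\eqref{apriori}, the functionals
$N^{1-d}\int\sum_xG\,\mu_t^N(\tau_x\tilde v)\,dt$, extended linearly in $Gv$, satisfy
the analogue of~\eqref{Xi} for the measure $dt\,du\,\bar\eta_\La^m\bar\mu_{t,u}$.
Along a further subsequence they converge to
$\iiint G\,v\,F\,\bar\eta_\La^m\,d\bar\mu_{t,u}\,du\,dt$, for some $F$ that is square
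integrable for this measure.

Now let $b\subset\La$, and let $\psi(\eta,\alpha)$ be bounded and local. Define $v$ by
\[
  \bar\eta_\La^m\,v=\tfrac12s_b^m\int k(r_b,\alpha)\,
  (\psi\circ\iota_b-\psi)\,B(d\alpha).
\]
Then $v$ is bounded and $\Pi_\La v=0$. Moreover
$\int g\,\bar\eta_\La^mv\,d\pi=\int\psi\,\nabla_bg\,d\nn_b^\pi$ for $\pi=\lambda$ and
$\pi=\bar\mu_{t,u}$. Comparing with~\eqref{omega}, we see that $\omega_b$ and
$\nabla_bF$ have the same integral against every $G\psi$. Hence $\omega_b=\nabla_bF$,
and $\omega$ is closed almost everywhere.

Next we show that $\omega$ is orthogonal to the exact forms. Let $g$ be bounded and
local, and let $G$ be smooth with compact support in $(0,t_*)\times\T^d$. Multiply
\[
  \frac d{dt}\mu_t^N(\tau_xg)=-N^2\sum_b\E_b(f,\tau_xg)
\]
by $N^{-d-1}G(t,x/N)$, sum over $x$ and integrate in time. The left side is $O(1/N)$.
By~\eqref{omega},
\begin{equation}\label{harm}
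  \iint G\,\Big\langle\sum_b\int\omega_b\nabla_bg\,d\nn_b^T\Big\rangle\,du\,dt=0 .
\end{equation}
To separate the temperatures, replace $g$ by $g\,\psi(\bar\eta_{\La_n}/\gamma)$, with
$\psi$ smooth and compactly supported. The second factor changes only on the
$O(n^{d-1})$ boundary bonds of $\La_n$. On each of them its gradient is at most
$Cn^{-d}s_b$, and it vanishes unless the sites of $\La_n\setminus b$ have mean energy
at most $C$. Under $\nu_T$ this event is independent of $s_b$, and for large $n$ it
has probability at most $CT^{-3}$. So the gradient has norm at most $Cn^{-d}$ in
$L^2(\nn_b^T)$, uniformly in $T$. Letting $n\to\infty$, we obtain~\eqref{harm} with
the additional factor $\psi(T)$ inside the bracket. Therefore
$(\omega,\nabla\Gamma_g)_T=0$ almost everywhere, simultaneously for a countable
family of $g$. We choose this family uniformly dense in the compactly supported
continuous functions on each box. The identity then extends to all bounded local
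$g$ by approximation.

By Theorem~\ref{CF}, $\omega$ is the projection of some $\omega^p$ onto the orthogonal
complement of the exact forms. So~\eqref{GK} and polarisation give~\eqref{fourier}.
Lemma~\ref{slope} shows that $p$ is measurable. Finally, take $V=G\sigma_i$ with $G$
smooth. By~\eqref{sigma},
\[
  \Xi_i^N(V)=N^{1-d}\int\sum_xG(t,x/N)\,
  \mu_t^N\big(\eta_{x+e_i}^m-\eta_x^m\big)\,dt
  \longrightarrow-c_m\iint\partial_iG\,\av{T^m},
\]
where we summed by parts and used~(i). By~\eqref{omega} and Lemma~\ref{slope} the
limit also equals $mc_m\iint G\av{T^{m+1}p_i}$. This is~\eqref{grad}.
\end{proof}

We now insert~\eqref{dS} into $P_N$. Bonds disjoint from $A$ do not contribute. Write
$P_N=P_N^{\rm int}+P_N^{\partial}$, according to whether the bond lies in $A$ or has
exactly one site in $A$.

\emph{Interior bonds.} For $b\subset A$ we have
$\E_b(f,\log f_A)\geq4\E_b(\sqrt{f_A})\geq0$, and $\E_b(\sqrt{f_A})\leq\E_b(\sqrt f)$
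by convexity. Let $V$ be a test function such that $V_x$ depends only on sites in
$A$. Apply $4X^2\geq4XX'-X'^2$ with $X=N\nabla_b\sqrt{f_A}$ and $X'=V_x\sqrt{f_A}$.
With~\eqref{sqrt} we get
\[
  N^2\E_b(f,\log f_A)\geq2N\!\int V_x\nabla_bf\,d\nn_b-\int V_x^2f\,d\nn_b
  -2N\|V\|_\infty\E_b(\sqrt f).
\]
The total weight in $P_N$ of the sets $A$ that contain $b$ and the support of $V_x$
converges uniformly to $\Theta(t,x/N)$. The last term is negligible
by~\eqref{apriori}. We sum over the bonds, use~\eqref{omega} and~(i), and optimise
over a test function for each direction. By~\eqref{fourier},
\begin{equation}\label{interior}
  \liminf_NP_N^{\rm int}(t_1)\geq\int_0^{t_1}\!\!\int\Theta\,\av{\|\omega\|_T^2}
  =\kappa\int_0^{t_1}\!\!\int\Theta\,\av{T^{m+2}|p|^2}.
\end{equation}

\emph{Boundary bonds.} Fix $e=\pm e_i$, and consider the pairs $(a,x)$ with
$x\in A_a$ and $x+e\notin A_a$. Let $\Av$ denote the average over these pairs and over
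$t\in[0,t_*]$. Every site $x$ occurs in the same number of pairs. By the symmetry
in~\eqref{K} we may orient the bond as $b=(x,x+e)$, so that the energy at $x$ after
the exchange is $\eta_x'=\alpha s_b$. Define
\[
  \mathsf L=\nabla_b\log f_{A_a},\qquad
  \hat T=\frac1{\gamma n}\sum_{j=1}^n\eta_{x-je},\qquad
  v_n=\Big[\frac{\eta_x-\eta_x'}{\hat T}\Big]_n .
\]
The next lemma says that energy entering a cube brings with it the entropy
predicted by the Clausius relation.

\begin{lemma}\label{Clausius}
$\displaystyle\lim_{n\to\infty}\limsup_{N\to\infty}
\Av\int(\mathsf L-v_n)_+^2\,f\,d\nn_b=0$.
\end{lemma}

\begin{proof}
The total mass of $\Av f\,d\nn_b$ is bounded. It suffices to prove that
$\mathsf L-v_n$ tends to zero in this measure, and that $\mathsf L_+$ and $v_n$ have
bounded third moments. All limits are taken as $N\to\infty$ and then $n\to\infty$.

Let $\zeta$ be the configuration in $A_a\setminus\{x\}$, and let $\pi(z)$ be the
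conditional density of $\eta_x$ given $\zeta$ with respect to $\lambda$. Then
$\mathsf L=\log\pi(\eta_x')-\log\pi(\eta_x)$, and $\hat T$ is a function of $\zeta$. We
claim that
\begin{equation}\label{TV}
  \Av\int\big\|\pi\lambda-\nu^1_{\hat T}\big\|_{\rm TV}\,d\mu_t^N\longrightarrow0 .
\end{equation}
The integral is the distance between the law of $(\zeta,\eta_x)$ and the law
obtained by drawing $\eta_x$ from $\nu^1_{\hat T}$. Let
$I=\{x,x+e,\dots,x+ne\}$. This segment meets $A_a$ only at $x$. By~\eqref{gap}, for
every $\ee>0$,
\[
  \|f-\Pi_If\|_{L^1(\lambda)}
  \leq C_n\ee^{-m/2}\Big(\sum_{b'\subset I}\E_{b'}(\sqrt f)\Big)^{1/2}
  +2\mu_t^N(\bar\eta_I<\ee).
\]
By~\eqref{apriori} and~(i), the average of the left side tends to zero as
$N\to\infty$. So we may replace $f$ by $\Pi_If$, which does not change the joint law
of $\zeta$ and $\bar\eta_I$. Given these, $\eta_x$ is now $(n+1)\bar\eta_I$ times a
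Beta$(\gamma,n\gamma)$ variable. Its law is within $o_n(1)$ of
$\nu^1_{\bar\eta_I/\gamma}$ in total variation, uniformly in $\bar\eta_I$ by scaling.
Finally $\bar\eta_I/(\gamma\hat T)\to1$ in probability, by~(i) and the law of large
numbers under $\nu_T$. This proves~\eqref{TV}.

For $\ee>0$ let $\beta(z)$ be the indicator that
$|\log\pi(z)+\gamma\log\hat T+z/\hat T|>\ee$. By~\eqref{TV},
$\Av\mu_t^N(\beta(\eta_x))\to0$. H\"older's inequality and the energy bound give
$\Av\int\beta(\eta_x)f\,d\nn_b\to0$. By the invariance under $\iota_b$,
\[
  \int\beta(\eta_x')f\,d\nn_b\leq2\int\beta(\eta_x)f\,d\nn_b+2\E_b(\sqrt f),
\]
so the average of the left side tends to zero too. When both indicators vanish,
$|\mathsf L-(\eta_x-\eta_x')/\hat T|\leq2\ee$. By~(i), the truncation in $v_n$ acts on
a set of vanishing measure. Thus $\mathsf L-v_n\to0$ in measure.

The function $v_n$ is invariant under scaling. By~(i), its third moment converges as
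$N\to\infty$ to a constant multiple of $\iint\av{T^m}\int|v_n|^3d\nn_b^1$. This is
bounded in $n$. To treat $\mathsf L_+$, let
$\tilde\pi(z)=z^\gamma\pi(z)/\Gamma(\gamma)$. This is the conditional Lebesgue density
of $\log\eta_x$, evaluated at $\log z$. Since $\eta_x\leq s_b$,
\[
  \mathsf L_+\leq\log^+\tilde\pi(\alpha s_b)+\log^-\tilde\pi(\eta_x)
  +\gamma\log(1/\alpha).
\]
Under $B$ the variable $\log\alpha$ has a bounded density, because $\gamma\geq1$. Hence
$\int\tilde\pi(\alpha s_b)B(d\alpha)\leq C$. Distinguishing whether
$|\log\eta_x|\leq e^{y/2}$, we also find
\[
  \mu_t^N\big(\tilde\pi(\eta_x)<e^{-y}\big)
  \leq2e^{-y/2}+e^{-y/2}\mu_t^N(|\log\eta_x|).
\]
By~\eqref{apriori}, all three terms have exponential tails under
$\Av\mu_t^N\otimes B$, uniformly in $N$. So all moments of $\mathsf L_+$ under this
measure are bounded. H\"older's inequality in $\alpha$, with~\eqref{K}, and then in
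$\eta$, with $m<1$, gives $\Av\int\mathsf L_+^3f\,d\nn_b\leq C$.
\end{proof}

The function $D=\mathsf L-v_n$ changes sign under $\iota_b$, and so does $\nabla_bf$.
By~\eqref{sqrt}, $\nabla_bf\geq2\sqrt f\,\nabla_b\sqrt f$. Therefore
\[
  \E_b(f,\log f_{A_a})-\int v_n\nabla_bf\,d\nn_b=2\int D_+\nabla_bf\,d\nn_b
  \geq-4\,\E_b(\sqrt f)^{1/2}\Big(\int D_+^2f\,d\nn_b\Big)^{1/2}.
\]
The weight of the bond $(x,x+e)$ in $P_N^\partial$ is
$|\La_R|^{-1}\sum_aw(t,a/N)$, the sum being over the pairs $(a,x)$. Multiplied by
$N$, it converges uniformly to $W_e(t,x/N)$. Here $W_e(t,u)$ is $(2\delta)^{-1}$ times
the mean of $w(t,\cdot)$ over the face of $u+[-\delta,\delta]^d$ with centre
$u-\delta e$. By the Cauchy--Schwarz inequality and~\eqref{apriori}, the error terms
contribute at least $-C_\delta(\Av\int D_+^2f\,d\nn_b)^{1/2}$ to $P_N^\partial$. This
vanishes in the limit by Lemma~\ref{Clausius}.

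To the main term we apply~\eqref{omega}. By scaling, the squared distance between
$v_n$ and $(\eta_x-\eta_x')/T$ in $L^2(\nn_b^T)$ is $T^m\,o_n(1)$. So, as $n\to\infty$,
the pairing of $v_n$ with $\omega_b$ converges in $L^1(dt\,du\,Y)$ to
$T^{-1}(\omega,\omega^e)_T=\kappa T^{m+1}p\cdot e$. Since
$W_{-e_i}-W_{e_i}=\partial_i\Theta$, summing over $e$ gives
\begin{equation}\label{boundary}
  \liminf_NP_N^\partial(t_1)
  \geq-\kappa\int_0^{t_1}\!\!\int\nabla\Theta\cdot\av{T^{m+1}p}.
\end{equation}

We add~\eqref{interior} and~\eqref{boundary}. Expanding
$T^m\Theta\,|Tp-\nabla\Theta/\Theta|^2\geq0$ gives
\[
  \Theta T^{m+2}|p|^2-T^{m+1}p\cdot\nabla\Theta
  \geq T^{m+1}p\cdot\nabla\Theta-T^m|\nabla\Theta|^2/\Theta .
\]
An integration by parts using~\eqref{grad} yields~\eqref{eqLEI}. \qed

\subsection{Proof of Theorem~\ref{HL}}

We may assume that $\mathcal H(\mu_0^N|\nu_{\theta_0}^N)=O(N^d)$. The entropy
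inequality then bounds the mean total energy by $CN^d$, and it follows that
$\mathcal H(\mu_0^N|\nu)=O(N^d)$.

We may also assume that $\mu_0^N$ is regular. Indeed, fix $N$, truncate the density
with respect to $\nu$ to $[1/n,n]$, and normalise. As $n\to\infty$, the initial relative
entropy converges by dominated convergence, and the law at time $t$ converges in
total variation. Relative entropy is lower semicontinuous. So for a given $t$ we can
choose $n=n(N)$ such that the entropy at time $0$ increases by at most one and the
entropy at time $t$ decreases by at most one.

Pass to a subsequence that realises the upper limit at the given time, and then to
one provided by Theorem~\ref{LEI}. Write $\theta_x=\theta(t,x/N)$. The relative entropy
of the marginals of $\mu_t^N$ and $\nu_{\theta_t}^N$ on $A$ is
\begin{equation}\label{HA}
  H_A=-S_A+\sum_{x\in A}\big\{\mu_t^N(\eta_x)/\theta_x+\gamma\log\theta_x\big\}.
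\end{equation}
Let $H=H_{\T_N^d}$ and $h(t)=\limsup_NN^{-d}H(t)$. By~\eqref{apriori}, $N^{-d}H(t)$ is
bounded uniformly in $N$ and $t\leq t_*$.

Take $w_0=\frac12\min\theta$ and $w=\theta-w_0$, and define the \emph{weighted
relative entropy}
\[
  W=w_0H+\frac1{|\La_R|}\sum_aw(t,a/N)\,H_{A_a}.
\]
By~\eqref{Shearer}, $w_0H\leq W\leq(\max\theta)H$. The total weight of the site $x$
is $\theta_x+O(\delta)$. Hence, by~\eqref{HA},
\[
  W=-w_0S_{\T_N^d}-\frac1{|\La_R|}\sum_aw(t,a/N)S_{A_a}
  +\sum_x\mu_t^N(\eta_x)+\gamma\sum_x\theta_x\log\theta_x+O(\delta N^d).
\]
The third term is constant in time. This is the reason for the weight. We subtract
the values at $0$ and $t_1$, and use~\eqref{HA} once more in the terms where the time
derivative falls on $w$. This gives
\begin{multline}\label{W}
  \frac{W(t_1)-W(0)}{N^d}=-P_N(t_1)+O(\delta)\\
  +N^{-d}\int_0^{t_1}\Big\{\frac1{|\La_R|}\sum_a\partial_t\theta_a\,H_{A_a}
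  -\sum_x\partial_t\theta_x\Big(\frac{\mu_t^N(\eta_x)}{\theta_x}-\gamma\Big)\Big\}dt .
\end{multline}
By~\eqref{Shearer}, the first term in the braces is at most
$\|\partial_t\theta\|_\infty H$.

The weight $\Theta$ equals $\theta^\delta$, which is within $O(\delta)$ of $\theta$ in
$C^2$. Equation~\eqref{heat} says that
$\kappa(\Delta\theta+m|\nabla\theta|^2/\theta)=\gamma\theta^{-m}\partial_t\theta$, and it
implies $\int\partial_t\theta\,du=0$. So~\eqref{eqLEI} becomes
\begin{equation}\label{P}
  \limsup_N\big(-P_N(t_1)\big)\leq\gamma\int_0^{t_1}\!\!\int\partial_t\theta\,
  \frac{\av{(T/\theta)^m}-1}m\,du\,dt+O(\delta).
\end{equation}

We now conclude as in~\cite{DSZ}. Introduce the block variables, the quasi-potential
and the rate function
\begin{gather*}
  z_x=\frac1{\gamma|\La_\ell|}\sum_{y\in x+\La_\ell}\frac{\eta_y}{\theta_y},\\
  \Psi(z)=\gamma\Big(\frac{z^m-1}m-(z-1)\Big),\qquad I(z)=\gamma(z-1-\log z).
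\end{gather*}
By Theorem~\ref{LEI}(i) and the law of large numbers, we can replace
$\av{(T/\theta)^m}$ in~\eqref{P} by $\mu_t^N(z_x^m)$. The error vanishes as $N\to\infty$
and then $\ell\to\infty$. In~\eqref{W} we can replace $\eta_x/\theta_x$ by $\gamma z_x$,
with an error $O(\ell/N)$. Letting $\delta\to0$, we arrive at
\begin{multline}\label{almost}
  w_0h(t_1)\leq(\max\theta)\,h(0)+\|\partial_t\theta\|_\infty\int_0^{t_1}h\,dt\\
  +\limsup_{\ell\to\infty}\limsup_{N\to\infty}N^{-d}\int_0^{t_1}\sum_x
  \partial_t\theta_x\,\mu_t^N\big(\Psi(z_x)\big)\,dt .
\end{multline}
Since $\log z\leq(z^m-1)/m\leq z-1$, the quasi-potential is bounded by the rate
function:
\[
  |\Psi(z)|\leq I(z)\quad\text{for all }z>0 .
\]
Put $n=|\La_\ell|$. Under $\nu_{\theta_t}^N$ the variable $\gamma nz_x$ has the Gamma
distribution of shape $\gamma n$. Chernoff's bound gives
$\nu_{\theta_t}^N(nI(z_x)\geq y)\leq2e^{-y}$, so the mean of $e^{nI(z_x)/2}$ is at most
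$3$. By the entropy inequality on $x+\La_\ell$ and~\eqref{Shearer},
\begin{equation}\label{rate}
  N^{-d}\sum_x\mu_t^N\big(I(z_x)\big)\leq2N^{-d}H+\frac{2\log3}{|\La_\ell|}.
\end{equation}
Inserting this into~\eqref{almost}, we obtain
\[
  w_0h(t_1)\leq(\max\theta)\,h(0)+3\|\partial_t\theta\|_\infty\int_0^{t_1}h\,dt .
\]
Gronwall's inequality proves the first assertion. If $h(0)=0$, then~\eqref{LLN}
follows from~\eqref{rate} and the bound $|z-1|\leq\ee+C_\ee I(z)$, which holds for
every $\ee>0$. \qed

\subsection{Proof of Corollary~\ref{GGcor}}

We have to verify~\eqref{K}. The symmetries are clear from the formulae. The
kernel~\eqref{GG3} satisfies
\[
  \sqrt2\leq k(r,\alpha)\leq\sqrt2\,\big(\alpha(1-\alpha)\big)^{-1/2}.
\]
The density of $B$ is proportional to $(\alpha(1-\alpha))^{1/2}$, so we can take
$\ee_0=1$.

For~\eqref{GG2} we have $k\geq\pi/2$, because $u_+\leq1$. Moreover
$u_+\geq\min\{\alpha,1-\alpha\}$ and $u_+-u_-=|1-r-\alpha|$. The singularity of
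$\mathsf K$ at one is logarithmic, and hence
\[
  k(r,\alpha)\leq C\big(\alpha(1-\alpha)\big)^{-1/2}
  \Big(1+\log\frac1{|1-r-\alpha|}\Big).
\]
Here $B$ is Lebesgue measure. By H\"older's inequality, \eqref{K} holds with
$\ee_0=1/2$. \qed

\end{document}
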